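# Stable matrix completion at the optimal sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time estimator that recovers an $n\times n$ matrix of rank $r$ and incoherence $\mu$ from $O(\mu rn\log n)$ random noisy entries. This many entries are needed even without noise. The Frobenius error is optimal up to an absolute constant, for adversarial and for random noise, at every noise level and with no condition on the singular values. This removes the factor $\sqrt n$ from the guarantee of Candès and Plan and settles a problem raised by Kelner, Li, Liu, Sidford and Tian. The estimator iterates a convex relaxation of Klopp's rank-penalized estimator. Its analysis rests on a new restricted isometry property for entry sampling.

## 1. The problem and previous results

Let $M\in\mathbb R^{n_1\times n_2}$ have rank $r\ge1$, and put $n=n_1+n_2$. Let $P_U,P_V$ be the orthogonal projectors onto its column and row spaces. Call $M$ **$\nu$-incoherent** if all diagonal entries of $P_U$ and $P_V$ are at most $\nu$. Standard $\mu$-incoherence gives $\nu=\mu r/\min(n_1,n_2)$.

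Each position belongs to the observed set $\Omega$ independently with probability $p$. We assume
$$p\ge C_0\,\nu\log n, \tag{1}$$
which corresponds to $O(\mu rn\log n)$ observations.

We write $X_\Gamma$ for $X$ with its entries outside $\Gamma$ set to zero, and $\mathcal RX=X_\Omega/p$. The operator, Frobenius and nuclear norms are $\|X\|$, $\|X\|_F$ and $\|X\|_*$. The largest absolute entry is $\|X\|_\infty$, and the largest Euclidean row norm is $\|X\|_{2,\infty}$. The set $\mathcal S_k$ consists of the matrices with at most $k$ nonzero entries in each row and each column. The letters $C,c,C_0,C_1$ denote absolute constants, and $C,c$ may change from line to line.

**Without noise**, order $\mu rn\log n$ observations are necessary [6]. Hariri [12] and Yan et al. [24] recently proved that this many suffice for nuclear norm minimization, removing a factor $\log(\mu r)$ from [10]. Cai, Lu and You [4] come within a logarithmic factor by nonconvex methods.

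**With noise**, the best guarantees known to us are the following.

- *Adversarial noise $F$ on the observed entries.* Candès and Plan [5] obtain error $O(\sqrt n\,\|F\|_F/\sqrt p)$, a factor $\sqrt n$ above their oracle bound. Krahmer and Stöger [20] show that a dimension factor is present in the geometry of the nuclear norm program.
- *An arbitrary perturbation $N$ fixed before sampling.* Kelner et al. [15] obtain error $r^{3/2+o(1)}\|N\|_F$ from $\tilde O(nr^{2+o(1)})$ observations, for polylogarithmic $\mu$. They raise the problem of reaching $O(\|N\|_F)$.
- *Independent noise of size $\sigma$.* The estimators in [17, 18, 19, 22] have error $\max(\sigma,\|M\|_\infty)\sqrt{nr/p}$, up to logarithms. This bound does not vanish with $\sigma$. The rate $\sigma\sqrt{nr/p}$ is reached in [7, 16] up to powers of the condition number $\kappa$, with sample size quadratic in $r$. For example, [7] needs $\kappa^4\mu^2r^2n\log^3n$ observations, and noise that is small relative to the least singular value.
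- *Gross outliers.* Cherapanamjeri, Gupta and Jain [8] tolerate a fraction $c/(\mu r)$ in each row and column, fixed before sampling, using $\tilde O(\mu^2r^2n)$ observations.

We obtain the optimal order in all four settings under (1) alone.

## 2. The estimator and the results

Klopp [17] uses the known sampling distribution to replace the empirical quadratic loss by its expectation, and penalizes the rank. For matrix completion her estimator is
$$\arg\min_X\ \|X-Y/p\|_F^2+\lambda\operatorname{rank}X,$$
where $Y$ is the data matrix, supported on $\Omega$. By trace duality, the penalty absorbs the noise once $\sqrt\lambda$ exceeds a multiple of its operator norm. No singular value gap is needed. However, that noise includes the sampling error $(\mathcal R-I)M$, which is the source of the term $\|M\|_\infty$.

We re-center her criterion at the current estimate, so that the sampling error acts only on the current error. We also replace the rank by the trace of a relaxed incoherent projector.

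**The estimator.** The parameters are $\nu$, a penalty $\lambda\ge0$, an integer $k\ge0$ and a tolerance $\zeta\ge0$. Put $\eta=1/200$ and $X_0=0$. For $t=0,1,\dots$:

1. Let $D_t=Y-(X_t)_\Omega$, and let $O_t$ be a nearest point to $D_t$ in $\mathcal S_k$, in Frobenius norm. Put $G_t=X_t+(D_t-O_t)/p$.
2. Over $X$ and symmetric $P,Q,S,S'$, minimize
$$\|X-G_t\|_F^2+\lambda\operatorname{tr}P+\eta(\operatorname{tr}S+\operatorname{tr}S') \tag{2}$$
subject to $P\preceq I$, $Q\preceq I$, all diagonal entries of $P$ and $Q$ being at most $\nu$, and
$$\begin{pmatrix}P&X-PX_t\\ (X-PX_t)^\top&S\end{pmatrix}\succeq0,\qquad
\begin{pmatrix}Q&(X-X_tQ)^\top\\ X-X_tQ&S'\end{pmatrix}\succeq0. \tag{3}$$
Let $X_{t+1}$ be the $X$-component of any feasible point whose value is within $\zeta$ of the minimum.

Step 1 is a maximum-weight bipartite $b$-matching problem with weights $(D_t)_{xy}^2$. Step 2 is a semidefinite program with bounded sublevel sets. It has the strictly feasible point $P=\frac\nu2I$, $Q=\frac\nu2I$, $X=\frac\nu2X_t$, $S=I$, $S'=I$. Every iteration uses the same sample.

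Our bounds contain the optimization error
$$\omega_t=4^{-t}\|M\|_F^2+C\zeta .$$
It can be brought below any $\omega>0$ in time polynomial in the size of the problem and in $\log(1/\omega)$.

**Theorem 1.** Let $M$ be $\nu$-incoherent of rank $r$, and assume (1). With probability at least $1-n^{-10}$, the set $\Omega$ has the following property. Let
$$Y=M_\Omega+F+W+O,$$
where $F,W,O$ are any matrices supported on $\Omega$, and suppose that
$$O\in\mathcal S_k,\qquad k\le10^{-7}p/\nu,\qquad \sqrt\lambda\ge40\|W\|/p .$$
Then, for all $t$,
$$\|X_t-M\|_F^2\le C\left(\frac{\|F\|_F^2}{p}+\lambda r+\frac{k^2n\nu\|W\|_\infty^2}{p^2}\right)+\omega_t .$$

**Corollary 2.** Let $M$ be as above and assume (1). Each of the following holds with probability at least $1-2n^{-10}$.

(a) *Adversarial noise and outliers.* Take $\lambda=0$ and $k\le10^{-7}p/\nu$. Simultaneously for all $Y=M_\Omega+F+O$ with $F,O$ supported on $\Omega$ and $O\in\mathcal S_k$,
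$$\|X_t-M\|_F^2\le C\|F\|_F^2/p+\omega_t .$$

(b) *Random noise.* Let $Y=(M+\xi)_\Omega$. Suppose the entries of $\xi$ are centered, independent of each other and of $\Omega$, and satisfy $\mathbb E\exp(\xi_{xy}^2/\sigma^2)\le2$. Take $k=0$ and $\lambda=C_1\sigma^2n/p$. Then
$$\|X_t-M\|_F^2\le C\sigma^2nr/p+\omega_t .$$

For square matrices, part (a) lets an adversary who has seen $\Omega$ replace a fraction $c/(\mu r)$ of the observations in each row and column by arbitrary values.

The next theorem is an oracle inequality with leading constant close to one. It makes no assumption on the matrix being sampled.

**Theorem 3.** Fix any matrix $A$ and any $\nu$-incoherent $M$, and assume (1). Run the estimator on $Y=A_\Omega$ with $\lambda=0$ and $k=\lceil20\log n\rceil$. Put $\bar X_t=\sum_{i=1}^t4^iX_i\big/\sum_{i=1}^t4^i$. With probability at least $1-2n^{-10}$, for all $t\ge1$,
$$\|\bar X_t-A\|_F^2\le\Big(1+\frac{C\nu\log n}{p}\Big)\|M-A\|_F^2+\omega_t .$$

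So $O(\mu rn\log n/\varepsilon)$ observations give a $(1+\varepsilon)$-approximation. Taking $A=M+N$ gives the error $O(\|N\|_F)$ sought in [15].

**Theorem 4.** Let $M$ be $\nu$-incoherent, $0<\delta<1$ and $p\ge C\delta^{-4}\nu\log n$. With probability at least $1-n^{-10}$, every $\nu$-incoherent $X$ satisfies
$$(1-\delta)\|X-M\|_F^2\le p^{-1}\|(X-M)_\Omega\|_F^2\le(1+\delta)\|X-M\|_F^2 .$$

In particular, $O(\mu rn\log n)$ observations determine $M$ among all matrices with the same incoherence bound. That statement appeared in [1] and was later withdrawn because of a problem in its proof; see [12].

**Remarks.** The estimator needs neither $r$ nor $\|F\|_F$. It does not need $\mu$ either, since one may set $\nu=p/(C_0\log n)$. If $r$ is known, truncating the SVD of the output gives a matrix of rank at most $r$ and at most doubles the distance to $M$. Our constants are not optimized, and the algorithm is slower than those of [4, 15]. We make no claim about nuclear norm minimization itself.

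**Borrowed ideas.** Iterating a spectral estimator on residuals goes back to [14]. Row and column trimming of outliers is used in [25], and relaxed projectors in [3]. Factorization norms were used for fast rates in [11]. Section 3 combines compression arguments [21], the level-set method of [13] and a log-determinant potential as in [9]. An entropic descent was recently used in [26] to save a logarithm in the restricted isometry property of Fourier matrices.

We use two standard inequalities.

**Bernstein's inequality** [23, Theorem 1.6]. Let $Z_i$ be independent centered $d_1\times d_2$ random matrices with $\|Z_i\|\le\beta$. Suppose $\|\sum\mathbb EZ_iZ_i^\top\|\le v$ and $\|\sum\mathbb EZ_i^\top Z_i\|\le v$. Then, with probability at least $1-(d_1+d_2)e^{-z}$,
$$\Big\|\sum Z_i\Big\|\le\sqrt{2vz}+\tfrac23\beta z.$$

**Chernoff's inequality.** A sum of independent $[0,1]$-valued variables with total mean at most $z/6$ exceeds $z$ with probability at most $2^{-z}$.

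## 3. A restricted isometry property

Put $E_\perp=(I-P_U)E(I-P_V)$ and $E_T=E-E_\perp$. The map $E\mapsto E_T$ is the orthogonal projection onto the subspace $T=\{E:E_\perp=0\}$. Define
$$\gamma(Z)=\min\{\|B\|_F\|B'\|_{2,\infty}:Z=BB'^\top\}.$$
The minimum is attained because the inner dimension can be taken at most $n$. The triangle inequality for $\gamma$ follows by scaling each factorization so that its two norms are equal, and concatenating the factors. Hence
$$\|E\|_M=\max\big\{\|E\|_F,\ \nu^{-1/2}\gamma(E_\perp),\ \nu^{-1/2}\gamma(E_\perp^\top)\big\}$$
is a norm.

**Lemma 5.** If $\Gamma$ has at most $m$ positions in each row and column, then $\|E_\Gamma\|_F\le3\sqrt{m\nu}\,\|E\|_M$.

*Proof.* Cauchy–Schwarz gives $\|(BB'^\top)_\Gamma\|_F^2\le m\|B\|_F^2\|B'\|_{2,\infty}^2$. Hence $\|Z_\Gamma\|_F\le\sqrt m\min\{\gamma(Z),\gamma(Z^\top)\}$ for every $Z$. Write
$$E=EP_V+P_UE(I-P_V)+E_\perp .$$
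The rows of $P_U$ and $P_V$ have norm at most $\sqrt\nu$. So for each of the three terms this minimum is at most $\sqrt\nu\|E\|_M$. ∎

**Proposition 6.** Let $0<\delta<1$ and $p\ge C\delta^{-4}\nu\log n$. With probability at least $1-n^{-10}$, for all matrices $E,E'$,
$$|\langle(\mathcal R-I)E,E'\rangle|\le\delta\|E\|_M\|E'\|_M .$$

To prove this, we describe $E$ to entrywise accuracy $2^{-j}$ by a short word, for each $j$, and take a union bound over words. The same potential function pays for all accuracies together. This is why only one logarithm appears.

A *word* is a finite string over an alphabet consisting of $1,\dots,n$ and a fixed number of signs and separators. There are at most $n^{C\ell}$ words of length $\ell\ge1$. We will repeatedly use the identity
$$\sum_{j\ge0}4^{-j}\sum_{i\le j}u_i=\frac43\sum_{i\ge0}4^{-i}u_i\qquad(u_i\ge0). \tag{4}$$

**Lemma 7.** For each $d\le n$ there is a decoding map from words to $d\times d$ matrices with the following property. Let $G\succeq0$ have diagonal entries at most $1$. Then there are words of lengths $\ell_0,\ell_1,\dots$ whose decodings $G^{(j)}$ satisfy
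$$\|G-G^{(j)}\|_\infty\le2^{-j},\qquad\sum_j4^{-j}\ell_j\le C(d+1).$$

*Proof.* Put $\Sigma=I+G$. For $K\succ0$ define
$$\Phi(K)=\operatorname{tr}(K\Sigma)-\log\det(K\Sigma)-d .$$
Then $\Phi\ge0$, because $u-1-\log u\ge0$ for $u>0$. Also $\Phi(I)\le\operatorname{tr}G\le d$.

Start from $K=I$ and run phases $j=0,1,\dots$, each beginning where the previous one ended. Write $\Psi=K^{-1}$ for the current inverse, and $\tau=2^{-j}$. In phase $j$, as long as $\|\Psi-\Sigma\|_\infty>\tau$, make one of two moves.

*First move.* If some $\Psi_{xx}>3$, add $\frac16e_xe_x^\top$ to $K$. The change in $\Phi$ is
$$\tfrac16\Sigma_{xx}-\log(1+\tfrac16\Psi_{xx})\le\tfrac13-\log\tfrac32<-\tfrac1{36}.$$

*Second move.* Otherwise choose $x,y$, possibly equal, with $|\Psi_{xy}-\Sigma_{xy}|>\tau$. Put $\theta=\frac\tau{36}\operatorname{sign}(\Psi_{xy}-\Sigma_{xy})$ and add $\theta(e_xe_y^\top+e_ye_x^\top)$ to $K$. The symmetric matrix
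$$L=\theta\,\Psi^{1/2}(e_xe_y^\top+e_ye_x^\top)\Psi^{1/2}$$
has $\|L\|_F\le2|\theta|\sqrt{\Psi_{xx}\Psi_{yy}}\le\tau/6$, so $K$ stays positive definite. Since $-\log(1+u)\le-u+u^2$ for $|u|\le\frac12$, the change in $\Phi$ is
$$2\theta\Sigma_{xy}-\log\det(I+L)\le2\theta(\Sigma_{xy}-\Psi_{xy})+\|L\|_F^2\le-\tau^2/36 .$$

Thus every move in phase $j$ lowers $\Phi$ by at least $4^{-j}/36$. If phase $j$ has $u_j$ moves, then $\sum_j4^{-j}u_j\le36d$. In particular, every phase ends.

Let $G^{(j)}=K^{-1}-I$ at the end of phase $j$. It can be reconstructed, without knowing $G$, from the type, indices and sign of each move so far, with a separator after each phase. This word has length at most $C\sum_{i\le j}(u_i+1)$. Words that do not encode a valid sequence of moves decode to zero. Now apply (4). ∎

**Lemma 8.** There is a decoding map from words to $n_1\times n_2$ matrices, depending only on $P_U,P_V,\nu$, with the following property. If $\|E\|_M\le\nu^{-1/2}$, there are words of lengths $\ell_0,\ell_1,\dots$ whose decodings $E^{(j)}$ satisfy
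$$\|E-E^{(j)}\|_\infty\le2\cdot2^{-j},\qquad\sum_j4^{-j}\ell_j\le C .$$

*Proof.* We describe $E_T$ and $E_\perp$ separately, each to accuracy $2^{-j}$, and concatenate the two words.

*The part $E_T$.* Let $\phi_{xy}=(e_xe_y^\top)_T$. Then
$$\|\phi_{xy}\|_F^2\le(P_U)_{xx}+(P_V)_{yy}\le2\nu,$$
and $\langle H,\phi_{xy}\rangle=H_{xy}$ for $H\in T$.

Start from $H=0$ and run phases $j=0,1,\dots$. In phase $j$, as long as some $|(E_T-H)_{xy}|>2^{-j}$, add $\pm2^{-j}\phi_{xy}/(2\nu)$ to $H$, with the sign of that entry. This lowers $\|E_T-H\|_F^2$ by at least $4^{-j}/(2\nu)$. The initial value is at most $1/\nu$, so the numbers $u_j$ of moves satisfy $\sum_j4^{-j}u_j\le2$. Record the moves as in Lemma 7 and apply (4).

*The part $Z=E_\perp$.* There are factorizations $Z=BB'^\top=L'L^\top$ with
$$\|B\|_F,\ \|L\|_F,\ \|B'\|_{2,\infty},\ \|L'\|_{2,\infty}\le1 .$$
Write $B_x$ and $L_y$ for rows. Then $|Z_{xy}|\le\min(\|B_x\|,\|L_y\|)$. For $s\ge0$ put
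$$I_s=\{x:2^{-s-1}<\|B_x\|\le2^{-s}\},\qquad J_s=\{y:2^{-s-1}<\|L_y\|\le2^{-s}\}.$$
Let $I_{\le s}$, $I_{<s}$ and $J_{\le s}$ denote the corresponding unions, and let $d_s=|I_{\le s}|+|J_{\le s}|$. By (4),
$$\sum_s4^{-s}d_s\le\tfrac{16}3\big(\|B\|_F^2+\|L\|_F^2\big)\le\tfrac{32}3 .$$

The rectangles $I_s\times J_{\le s}$ and $I_{<s}\times J_s$, for $0\le s\le j$, partition $I_{\le j}\times J_{\le j}$. Outside this set $|Z_{xy}|\le2^{-j}$, and we approximate $Z$ there by zero.

On $I_s\times J_{\le s}$ we have $2^sZ_{xy}=\langle2^sB_x,B'_y\rangle$. On $I_{<s}\times J_s$ we have $2^sZ_{xy}=\langle L'_x,2^sL_y\rangle$. So on each rectangle, $2^sZ$ is a block of the Gram matrix of at most $d_s$ vectors of norm at most one.

For each $s\le j$, list the rows and columns of the two rectangles. Then give the two words from Lemma 7 for accuracy $2^{-(j-s)}$, and call their total length $\ell_{s,j-s}$. This determines $Z$ to accuracy $2^{-j}$. The sum over $j$ of $4^{-j}$ times the length of this description is at most
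$$C\sum_{s\ge0}4^{-s}\sum_{i\ge0}4^{-i}(1+d_s+\ell_{s,i})\le C\sum_{s\ge0}4^{-s}(1+d_s)\le C. \qquad∎$$

*Proof of Proposition 6.* Fix $0<\varepsilon\le1/6$. For a function $f$ on positions, write
$$m(f)=\sum_{x,y}f(x,y),\qquad \hat m(f)=p^{-1}\sum_{(x,y)\in\Omega}f(x,y).$$

*The good event.* Consider any tuple of words $w=(w_0,\dots,w_j)$, with decodings $E^{(0)},\dots,E^{(j)}$. Let $|w|\ge1$ be its total length, counting an end marker after each word. Set $f_w(x,y)=(E^{(j)}_{xy})^2$ if
$$|E^{(i)}_{xy}|<2^{-i}/\varepsilon\ \text{ for all }i<j,\qquad 2^{-j}/\varepsilon\le|E^{(j)}_{xy}|\le3\cdot2^{-j}/\varepsilon,$$
and $f_w(x,y)=0$ otherwise. These functions do not depend on $\Omega$, and $0\le f_w\le h_j:=9\cdot4^{-j}/\varepsilon^2$.

Apply the scalar case of Bernstein's inequality with $\beta=h_j/p$ and $v=h_jm(f_w)/p$. With probability at least $1-2e^{-z}$,
$$|\hat m(f_w)-m(f_w)|\le\varepsilon\,m(f_w)+\frac{h_jz}{\varepsilon p}.$$
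Take $z=C|w|\log n$ and sum the failure probabilities over all tuples. With probability at least $1-n^{-10}$, every tuple satisfies
$$|\hat m(f_w)-m(f_w)|\le\varepsilon\,m(f_w)+\frac{C\,4^{-j}|w|\log n}{\varepsilon^3p}. \tag{5}$$

*Approximating a given $E$.* Assume (5), and let $\|E\|_M=\nu^{-1/2}$. Take the words from Lemma 8 and put $w^j=(w_0,\dots,w_j)$. By (4), $\sum_j4^{-j}|w^j|\le C$. By Lemma 5, $\|E\|_\infty\le3$.

If $E_{xy}=0$, no $j$ satisfies $|E^{(j)}_{xy}|\ge2^{-j}/\varepsilon$. If $E_{xy}\ne0$, there is a first such $j$. For that $j$ we also have $|E^{(j)}_{xy}|\le3\cdot2^{-j}/\varepsilon$. Indeed, when $j=0$ the entry is at most $5$ in absolute value. When $j\ge1$, comparison with $E^{(j-1)}$ bounds it by $2^{-j}(2/\varepsilon+6)$. Moreover $|E_{xy}-E^{(j)}_{xy}|\le2\varepsilon|E^{(j)}_{xy}|$.

Therefore $f=\sum_jf_{w^j}$ satisfies, at every position,
$$|E_{xy}^2-f(x,y)|\le5\varepsilon f(x,y),\qquad f(x,y)\le\tfrac94E_{xy}^2 .$$
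Summing (5) over $j$ gives $|\hat m(f)-m(f)|\le\varepsilon m(f)+C\log n/(\varepsilon^3p)$. Hence
$$\begin{aligned}|\langle(\mathcal R-I)E,E\rangle|&\le|\hat m(f)-m(f)|+5\varepsilon\big(\hat m(f)+m(f)\big)\\&\le C\Big(\varepsilon+\frac{\nu\log n}{\varepsilon^3p}\Big)\|E\|_M^2 .\end{aligned}$$
With $\varepsilon=c\delta$, the right side is at most $\frac\delta2\|E\|_M^2$. By homogeneity this holds for every $E$. Polarization, applied to $E,E'$ of unit norm, finishes the proof. ∎

*Proof of Theorem 4.* Let $E=X-M$, and let $P'$ project onto the column space of $X$. Since $E(I-P_V)=X(I-P_V)$,
$$E_\perp=(I-P_U)P'\cdot E(I-P_V).$$
The rows of $(I-P_U)P'$ have norm at most $2\sqrt\nu$. So $\gamma(E_\perp^\top)\le2\sqrt\nu\|E\|_F$, and by symmetry the same bound holds for $\gamma(E_\perp)$. Thus $\|E\|_M\le2\|E\|_F$. Apply Proposition 6 with $\delta/4$. ∎

## 4. Analysis of the estimator

From now on we work on the event of Proposition 6 with $\delta=10^{-5}$.

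Put $E_t=X_t-M$ and $b_t=\|E_t\|_F$. Let $(X_{t+1},P,Q,S,S')$ be the point computed at step $t$, and let $s^2=\operatorname{tr}S+\operatorname{tr}S'$ with $s\ge0$. Define $a_t\ge0$ by
$$a_0^2=\tfrac12\|M\|_F^2,\qquad a_{t+1}^2=\tfrac12b_{t+1}^2+\eta(b_t^2+s^2).$$
In particular, $b_t^2\le2a_t^2$.

**Lemma 9.** For all $t\ge0$,
$$\|E_t\|_M\le40a_t,\qquad\|E_{t+1}\|_*\le20\sqrt{r+\operatorname{tr}P}\;a_{t+1}.$$

*Proof.* The first bound holds for $t=0$ because $E_0=-M\in T$.

The first constraint in (3) implies $X_{t+1}-PX_t=P^{1/2}KS^{1/2}$ for some $K$ with $\|K\|\le1$. Since $M(I-P_V)=0$,
$$E_{t+1}(I-P_V)=P^{1/2}L,\qquad L=(P^{1/2}E_t+KS^{1/2})(I-P_V).$$
Here $\|L\|_F\le b_t+s\le20a_{t+1}$.

The rows of $P^{1/2}$ and of $P_UP^{1/2}$ have norm at most $\sqrt\nu$. Thus the factorization $(E_{t+1})_\perp=(I-P_U)P^{1/2}\cdot L$ gives
$$\gamma\big((E_{t+1})_\perp^\top\big)\le40\sqrt\nu\,a_{t+1}.$$
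The second constraint in (3) gives the same bound for $\gamma((E_{t+1})_\perp)$. This proves the first claim.

For the second claim,
$$\|E_{t+1}\|_*\le\|E_{t+1}P_V\|_*+\|P^{1/2}\|_F\|L\|_F\le\sqrt r\,b_{t+1}+\sqrt{\operatorname{tr}P}\,(b_t+s).$$
Apply Cauchy–Schwarz and $b_{t+1}^2+(b_t+s)^2\le400a_{t+1}^2$. ∎

**Lemma 10.** Let $Y=M_\Omega+F+W+O$, with $F,W,O$ supported on $\Omega$, $O\in\mathcal S_k$ and $k\le10^{-7}p/\nu$. For any matrix $A$, put $H=(F+W)/p-(A-M)$. Then
$$\begin{aligned}\|X_{t+1}-A\|_F^2+\tfrac34a_{t+1}^2+\lambda\operatorname{tr}P\le{}&\|M-A\|_F^2+\tfrac1{16}a_t^2+\lambda r+2\zeta+2\langle H,E_{t+1}\rangle\\&+\frac{Ck\nu}{p^2}\big(\|F\|_F^2+kn\|W\|_\infty^2\big).\end{aligned}$$

*Proof.* *Comparison with $M$.* The point
$$(X,P,Q,S,S')=(M,\ P_U,\ P_V,\ E_t^\top E_t,\ E_tE_t^\top)$$
is feasible. Indeed $M-P_UX_t=-P_UE_t$, so the first matrix in (3) is the Gram matrix of the columns of $[P_U,\,-E_t]$. The second is handled in the same way. The value of (2) at this point is $\|M-G_t\|_F^2+\lambda r+2\eta b_t^2$.

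The midpoint of this point and the computed one is feasible. Its value is the average of the two values minus $b_{t+1}^2/4$. The computed value exceeds it by at most $\zeta$, so
$$\|X_{t+1}-G_t\|_F^2+\lambda\operatorname{tr}P+\eta s^2+\tfrac12b_{t+1}^2\le\|M-G_t\|_F^2+\lambda r+2\eta b_t^2+2\zeta .$$
Add $\eta b_t^2$ to both sides, use $3\eta b_t^2\le a_t^2/32$, and expand the squares around $A$. This gives
$$\|X_{t+1}-A\|_F^2+a_{t+1}^2+\lambda\operatorname{tr}P\le\|M-A\|_F^2+\tfrac1{32}a_t^2+\lambda r+2\zeta+2\langle G_t-A,E_{t+1}\rangle. \tag{6}$$
By the definition of $G_t$,
$$G_t-A=(I-\mathcal R)E_t+(O-O_t)/p+H .$$

*The sampling error.* Proposition 6 and Lemma 9 give
$$|\langle(I-\mathcal R)E_t,E_{t+1}\rangle|\le0.016\,a_ta_{t+1}.$$

*The outliers.* Let $\Gamma$ be the union of the supports of $O$ and $O_t$. It has at most $2k$ positions in each row and column, so $|\Gamma|\le kn$. Lemmas 5 and 9 give $\|(E_i)_\Gamma\|_F\le170\sqrt{k\nu}\,a_i$ for all $i$.

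From $\|D_t-O_t\|_F\le\|D_t-O\|_F$ we get $\|O_t-O\|_F^2\le2\langle D_t-O,O_t-O\rangle$. Since $D_t-O=F+W-(E_t)_\Omega$,
$$\|O_t-O\|_F\le2\|(D_t-O)_\Gamma\|_F\le2\big(170\sqrt{k\nu}\,a_t+\|F\|_F+\sqrt{kn}\,\|W\|_\infty\big).$$
Using $k\nu/p\le10^{-7}$, we obtain
$$\frac{|\langle O-O_t,E_{t+1}\rangle|}p\le0.006\,a_ta_{t+1}+\frac{340\sqrt{k\nu}}p\big(\|F\|_F+\sqrt{kn}\,\|W\|_\infty\big)a_{t+1}.$$

*Conclusion.* Insert these bounds in (6). The terms in $a_ta_{t+1}$ contribute at most $\frac1{32}(a_t^2+a_{t+1}^2)$. The last term contributes at most
$$\tfrac18a_{t+1}^2+Ck\nu p^{-2}\big(\|F\|_F^2+kn\|W\|_\infty^2\big).$$
Rearranging proves the lemma. ∎

*Proof of Theorem 1.* Apply Lemma 10 with $A=M$, so that $H=(F+W)/p$. By Proposition 6,
$$p^{-1}\|(E_{t+1})_\Omega\|_F^2\le b_{t+1}^2+0.016\,a_{t+1}^2\le4a_{t+1}^2 .$$
Since $F$ is supported on $\Omega$,
$$2\langle F,E_{t+1}\rangle/p\le4a_{t+1}\|F\|_F/\sqrt p\le\tfrac14a_{t+1}^2+16\|F\|_F^2/p .$$

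As in [17], the rank penalty absorbs $W$. Trace duality and Lemma 9 give
$$2\langle W,E_{t+1}\rangle/p\le\sqrt{\lambda(r+\operatorname{tr}P)}\;a_{t+1}\le\tfrac14a_{t+1}^2+\lambda(r+\operatorname{tr}P).$$

The terms $\lambda\operatorname{tr}P$ cancel, and we obtain
$$a_{t+1}^2\le\tfrac14a_t^2+C\Big(\frac{\|F\|_F^2}p+\lambda r+\frac{k^2n\nu\|W\|_\infty^2}{p^2}+\zeta\Big).$$
Iterate this inequality and use $b_t^2\le2a_t^2$. ∎

*Proof of Corollary 2.* Part (a) is the case $W=0$.

For (b), take $W=\xi_\Omega$ and $F=O=0$. It suffices to show that $\|\xi_\Omega\|\le C\sigma\sqrt{np}$ with probability at least $1-n^{-10}$.

Since $\nu\ge1/n$, condition (1) gives $np\ge C_0\log n$. By Chernoff's inequality, with probability at least $1-n^{-11}$ every row and column of $\Omega$ has at most $6np$ positions. Condition on such an $\Omega$.

Let $g$ have independent standard Gaussian entries, and let $q=\lceil\log n\rceil$. For a fixed pattern $\Omega$ with at most $d$ positions in each row and column, [2, Theorem 3.1] gives $\mathbb E\|g_\Omega\|\le C(\sqrt d+\sqrt{\log n})$. Gaussian concentration then gives $(\mathbb E\|g_\Omega\|^{2q})^{1/(2q)}\le C\sqrt{np}$.

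Let $\tilde\xi$ be $\xi$ minus an independent copy. The odd moments of its entries vanish, and the even moments are at most those of $C\sigma g_{xy}$. By Jensen's inequality and termwise comparison of the traces,
$$\mathbb E\|\xi_\Omega\|^{2q}\le\mathbb E\operatorname{tr}\big[(\tilde\xi_\Omega\tilde\xi_\Omega^\top)^q\big]\le(C\sigma)^{2q}\,\mathbb E\operatorname{tr}\big[(g_\Omega g_\Omega^\top)^q\big]\le n\,(C\sigma\sqrt{np})^{2q}.$$
Markov's inequality finishes the proof. ∎

## 5. Proof of Theorem 3

Put $N=A-M$ and $\Delta=\|N\|_F$. If $C_0$ is large, then $k=\lceil20\log n\rceil\le10^{-7}p/\nu$.

Let $\rho_x$ and $\chi_y$ be the Euclidean norms of row $x$ and column $y$ of $N$. Call a position *big* if
$$N_{xy}^2>\frac{6p}k\max(\rho_x,\chi_y)^2 .$$
Each row and column has at most $k/(6p)$ big positions. Write $N=N^b+N^s$, where $N^b$ is the restriction of $N$ to the big positions.

We apply Lemma 10 with $O=N^b_\Omega$, $F=N^s_\Omega$ and $W=0$. Then
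$$H=\Xi-N^b,\qquad\Xi=(\mathcal R-I)N^s .$$

Apply Chernoff's inequality to the number of observed big positions in each row and column. Apply it also to $\|F\|_F^2$, whose summands are at most $6p\Delta^2/k$ and whose mean is at most $p\Delta^2$. With probability at least $1-(n+1)2^{-k}$,
$$O\in\mathcal S_k,\qquad\|F\|_F^2\le6p\Delta^2 .$$

We next show that, with high probability,
$$|\langle H,E\rangle|\le C\sqrt{k\nu/p}\;\Delta\,\|E\|_M\quad\text{for all }E. \tag{7}$$
For the term $N^b$ this follows from Lemma 5 and Cauchy–Schwarz. For $\Xi$ we treat $E_T$ and $E_\perp$ separately.

*The part $E_T$.* Regard
$$\Xi_T=\sum_{x,y}\big(p^{-1}\mathbf 1_{(x,y)\in\Omega}-1\big)N^s_{xy}\,\phi_{xy}$$
as a vector of length $n_1n_2$. Bernstein's inequality applies with $v=2\nu\Delta^2/p$, $\beta=\Delta\sqrt{12\nu/(kp)}$ and $z=k$. It gives $\|\Xi_T\|_F\le C\Delta\sqrt{k\nu/p}$, which bounds $\langle\Xi,E_T\rangle$ as required.

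*The part $E_\perp$.* Let $\Xi'$ be the restriction of $\Xi$ to the positions with $\chi_y\ge\rho_x$. Write $\Xi'=\tilde\Xi\Lambda$, where $\Lambda=\operatorname{diag}(\chi_y)$ and $\tilde\Xi$ vanishes on the columns with $\chi_y=0$.

On these positions the coefficients $N^s_{xy}/\chi_y$ are at most $\sqrt{6p/k}$ in absolute value. Their squares sum to at most $1$ along each column. They also sum to at most $1$ along each row, because $\chi_y\ge\rho_x$. Bernstein's inequality with $v=1/p$, $\beta=\sqrt{6/(kp)}$ and $z=k$ gives $\|\tilde\Xi\|\le C\sqrt{k/p}$.

For an optimal factorization $E_\perp=BB'^\top$,
$$|\langle\Xi',E_\perp\rangle|\le\|\tilde\Xi\|\,\|B\|_F\|\Lambda B'\|_F\le C\sqrt{k/p}\;\Delta\,\gamma(E_\perp).$$
The transposed argument bounds $\langle\Xi-\Xi',E_\perp\rangle$ using $\gamma(E_\perp^\top)$. This proves (7).

The failure probabilities in this section total at most $(n+1)2^{-k}+(n+1)^2e^{-k}\le n^{-10}$.

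By (7) and Lemma 9,
$$2\langle H,E_{i+1}\rangle\le\tfrac12a_{i+1}^2+C(k\nu/p)\Delta^2.$$
Lemma 10 with $\lambda=0$ now gives, for all $i\ge0$,
$$\|X_{i+1}-A\|_F^2+\tfrac14a_{i+1}^2\le(1+Ck\nu/p)\Delta^2+2\zeta+\tfrac1{16}a_i^2 .$$
Multiply by $4^{i+1}$ and sum over $0\le i<t$. The terms in $a_i^2$ telescope, leaving at most $a_0^2/4$ on the right. Divide by $\sum_{i=1}^t4^i\ge4^t$ and use the convexity of $X\mapsto\|X-A\|_F^2$. ∎

## 6. Optimality

The following standard arguments show that Corollary 2 cannot be improved beyond constants.

**Sample size.** For square matrices with $\mu r\log n=o(n)$, order $\mu rn\log n$ observations are necessary even without noise [6, 12].

**Adversarial noise.** The data $M_\Omega$ arise from both matrices $(1\pm u)M$, with noise $F=\mp uM_\Omega$. Any estimator errs by at least $u\|M\|_F$ on one of them. On the event of Theorem 4, applied with $X=0$, this is at least $\|F\|_F/\sqrt{2p}$.

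**Gaussian noise.** Suppose $n_1\ge n_2$ and that some rank-$r$ matrix $M_0$ is $\nu/2$-incoherent. Let the columns of $V$ be an orthonormal basis of its row space. As $B$ ranges over any fixed bounded subset of $\mathbb R^{n_1\times r}$, all the matrices $uM_0+BV^\top$ have rank $r$ and are $\nu$-incoherent once $u$ is large. With noise variance $\sigma^2$, the Kullback–Leibler divergence between the data for $B$ and for $B'$ is $p\|B-B'\|_F^2/(2\sigma^2)$. The usual Fano bound in dimension $n_1r$ therefore forces squared error at least $c\sigma^2nr/p$ with constant probability.

**Outliers.** Let $M$ consist of one all-ones square block of side $\lceil1/\nu\rceil$. Changing the sign of one row of the block preserves incoherence. With high probability it changes only $O(p/\nu)$ observations. So no estimator tolerates $k\ge Cp/\nu$.
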